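\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\QQ}{\mathbb{Q}}\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cS}{\mathcal{S}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\cY}{\mathcal{Y}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rH}{\mathrm{H}}\newcommand{\m}{\mathrm{m}}
\newcommand{\ev}{\mathrm{ev}}\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\bd}{bd}\DeclareMathOperator{\spc}{sp}\DeclareMathOperator{\Ker}{Ker}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Deformations of rational threefolds]{Smooth deformations of rational threefolds\\ are birationally bounded}
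\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the smooth projective complex threefolds obtained from~$\P^3$ by any number of birational transformations and smooth projective deformations are birationally bounded. In particular, rationality of threefolds is deformation invariant outside a bounded family of birational types. For the proof we show that the minimal model program in a smooth family of threefolds can be resolved simultaneously, and that quantum cohomology bounds the degenerations of a del Pezzo fibration of degree at most~$3$ with arbitrary singularities.
\end{abstract}

\maketitle

\section{Introduction}

A basic open question about complex threefolds is whether rationality is constant in smooth projective families. Rationality is known to specialize in such families~\cite{dFF,KT}. On the other hand, it is not an open property for fourfolds~\cite{HPT}, and stable rationality is not an open property for threefolds~\cite{HKT}.

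A natural approach is to look for an object that deforms with a threefold and survives birational transformations. For a conic bundle~$X/S$ the expected object is the kernel category~$\Ker(X/S)$. Kuznetsov~\cite{K25} proved that it is preserved by spinor modifications, and used it to describe smooth and proper families of categories attached to smoothings of some nodal Fano threefolds. Birational invariance of such categories is known for surfaces~\cite{ESS}, but not for threefolds. However, their counterparts in quantum cohomology, the \emph{atoms} of~\cite{KKPY}, have both required properties. The counterpart of~$\Ker(X/S)$ was computed in~\cite{CKPZ}, which gave a proof of Shokurov's rationality criterion for conic bundles.

Two difficulties separate this from a statement about all threefolds. First, the minimal model program does not preserve smoothness of a family. Second, del Pezzo fibrations, unlike conic bundles, need not have smooth Mori models. The goal of this paper is to overcome both.

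\subsection{Deformations of rational threefolds}

We use the following notions.

\begin{definition}
{\sf Deformation-birational equivalence} is the equivalence relation on smooth projective threefolds generated by birational equivalence and by being fibers of a smooth projective family with connected base.

The {\sf birational degree}~$\bd(X)$ is the minimal degree of a hypersurface in~$\P^4$ birational to~$X$.
\end{definition}

Our main result is the following \emph{boundedness theorem}.

\begin{theorem}\label{thm:main}
There is a constant~$d_0$ such that~$\bd(X) \le d_0$ for every smooth projective threefold~$X$ that is deformation-birationally equivalent to~$\P^3$.
\end{theorem}

\begin{corollary}\label{cor:invariance}
If a smooth projective family of threefolds over a connected base has a rational fiber, then every fiber is birational to a hypersurface of degree at most~$d_0$ in~$\P^4$.
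\end{corollary}

Thus, all counterexamples to deformation invariance of rationality in dimension~$3$, if there are any, lie up to birational equivalence in a single family of finite type. There are no assumptions on the Picard number or on the singularities of Mori models.

\begin{remark}
We do not prove deformation invariance of rationality in full. What remains open concerns threefolds birational to terminal Fano threefolds or to a bounded family of del Pezzo fibrations of degree at most~$3$. We also do not compute~$d_0$.
\end{remark}

\subsection{Outline of the proof}

The first step, carried out in~\S\ref{sec:mmp}, removes the first difficulty.

\begin{theorem}\label{thm:mmp}
Let~$\cX \to D$ be a smooth proper family over a disc whose central fiber~$X_0$ is a projective threefold. Let~$Y$ be obtained from~$X_0$ by a sequence of steps of the minimal model program. After shrinking~$D$, there is a smooth proper family~$\cX' \to D$ such that~$X'_t$ is bimeromorphic to~$X_t$ for all~$t$, and~$X'_0$ is a projective resolution of~$Y$ which is an isomorphism over the smooth locus.
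\end{theorem}

Koll\'ar and Mori~\cite{KM} proved that the steps of the program deform. The new point is the simultaneous resolution, which we need in order to use deformation invariance of Gromov--Witten invariants. We deduce it from H.-K.~Chen's factorization theorem~\cite{Ch} and a version in families of Koll\'ar's description of flops~\cite{Ko}.

In~\S\ref{sec:quantum} we consider the number~$\m(X)$, the total dimension of those generalized eigenspaces of quantum multiplication by the Euler class whose even part has dimension at least~$3$. It is invariant under deformations and birational transformations by~\cite{Ir,KKPY}. Its nonvanishing is the obstruction to rationality used in~\cite{Cai,CKPZ}. We also define the \emph{bad points} of a del Pezzo surface over the function field of a curve. These are the points where either the monodromy is nontrivial or the critical values of some conic bundle collide, see Definition~\ref{def:bad}.

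\begin{theorem}\label{thm:bad}
Let~$X \to C$ be a morphism from a smooth projective threefold to a curve of positive genus. Assume its generic fiber is birational to a del Pezzo surface~$\Sigma$ of degree at most~$3$ and Picard number~$1$ over~$\CC(C)$. Then~$\Sigma$ has at most~$\m(X)$ bad points.
\end{theorem}

The proof does not compute any Gromov--Witten invariants. We use monodromy instead, an idea applied to other varieties in~\cite{BFGMP}.

Finally, in~\S\ref{sec:proof} we combine these results with~\cite{CKPZ} and with the Sarkisov program. As in~\cite{BLZ}, we control Sarkisov links through boundedness of weak Fano varieties.

\subsection{Application to del Pezzo fibrations}

Birational rigidity of sufficiently twisted del Pezzo fibrations with smooth total space goes back to Pukhlikov~\cite{Pu}. Our argument shows that, outside a bounded family, uniqueness of the fibration persists under all deformations of all smooth birational models.

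\begin{corollary}\label{cor:rigid}
There is a constant~$d_1$ with the following property. Let~$X$ be a smooth projective threefold with~$\bd(X) > d_1$, birational to a Mori fiber space over~$\P^1$ with fibers of degree~$d \le 3$. Then any threefold~$X'$ deformation-birationally equivalent to~$X$ has a pencil whose generic member is birational to a del Pezzo surface of degree~$d$ and Picard number~$1$. Every Mori fiber space birational to~$X'$ induces this pencil.
\end{corollary}

\subsection*{Conventions}

We work over~$\CC$, and cohomology has complex coefficients unless stated otherwise. Mori fiber spaces are projective, $\QQ$-factorial and terminal. We denote by~$D$ a disc centered at~$0$, which we shrink without notice. By generic projection, $\bd(X)$ is at most the degree of any projective variety birational to~$X$.

\section{Minimal model program in smooth families}\label{sec:mmp}

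\subsection{Resolutions with minimal Picard number}

All resolutions are assumed projective. Following~\cite{Ch}, we call a resolution~$X \to W$ {\sf P-minimal} if~$\rho(X)$ is the smallest possible. For a $\QQ$-factorial terminal threefold~$Y$ we denote by~$\delta(Y) = \rho(X/Y)$ the number of exceptional divisors of a P-minimal resolution. A {\sf P-flop} is the map~$X \dashrightarrow X^+$ induced by a diagram
\[
X \longrightarrow Y \dashrightarrow Y^+ \longleftarrow X^+,
\]
where the middle arrow is a flop of $\QQ$-factorial terminal threefolds and the other two are P-minimal resolutions.

\begin{theorem}[{\cite[Theorems~1.1, 1.2 and~\S7]{Ch}}]\label{thm:chen}
Let~$W$ be a normal projective threefold.
\begin{enumerate}
\item Let~$Y \to W$ be projective and birational, with~$Y$ terminal and $\QQ$-factorial and~$K_Y$ nef over~$W$. Then a P-minimal resolution of~$Y$ is an isomorphism over the smooth locus of~$Y$, and it is a P-minimal resolution of~$W$.
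\item The map from any resolution of~$W$ to any P-minimal resolution of~$W$ is a composition of smooth blow-downs and P-flops over~$W$. If both resolutions are P-minimal, only P-flops are needed.
\end{enumerate}
\end{theorem}

\subsection{Flops in families}

Let~$g \colon X \to Y$ be a proper morphism with~$g_*\cO_X = \cO_Y$ and~$R^1g_*\cO_X = 0$. By~\cite[(11.4)]{KM}, any deformation~$\cX/D$ of~$X$ induces a flat deformation~$\cY/D$ of~$Y$ and a morphism~$\cX \to \cY$ extending~$g$. We say that~$\cX$ {\sf descends} to~$\cY$.

\begin{lemma}\label{lem:flop}
Let~$Y \to V \leftarrow Y^+$ be a flop of projective $\QQ$-factorial terminal threefolds, and let~$\cY/D$ be a deformation of~$Y$. Then there is a deformation~$\cY^+/D$ of~$Y^+$ with~$Y^+_t$ bimeromorphic to~$Y_t$ for all~$t$. Moreover, there is a bijection~$y \mapsto y^+$ between the singular points of~$Y$ and~$Y^+$ such that the germs~$(\cY,y)$ and~$(\cY^+,y^+)$ are isomorphic over~$D$.
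\end{lemma}

\begin{proof}
The family~$\cY$ descends to a deformation~$\cV$ of~$V$. The morphism~$\cY \to \cV$ is small, and it is an isomorphism outside a subset of~$\cV$ finite over~$D$. So it is enough to construct~$\cY^+$ over the germ of~$\cV$ at each point~$v \in V$ to which curves are contracted. A relatively ample line bundle on~$Y$ extends over this germ, because the fibers have dimension at most~$1$. Hence~$\cY = \operatorname{Proj} \bigoplus_k \cO_\cV(kA)$ for a Weil divisor~$A$.

The point~$v \in V$ is terminal and its index-one cover deforms with it, see~\cite[(12.1.8)]{KM}. By the classification of terminal singularities~\cite{Mo} and the equivariant Morse lemma with parameters, there are two cases:
\[
\cV = \{x^2 = G(y,z,w,t)\}/\mu_r
\qquad\text{or}\qquad
\cV = \{xy = G(z,w,t)\}/\mu_r.
\]
In both cases~$\mu_r$ acts diagonally. In the second case the weights of~$x,y,z,w$ are~$1,-1,a,0$, the function~$G$ is invariant, $G(z,w,0)$ is reduced, and~$G(0,w,0) \ne 0$.

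In the first case consider the involution~$\iota \colon x \mapsto -x$. Since~$V/\iota$ is a quotient singularity, $\iota$ acts on the local class group of~$V$ by~$-1$, up to torsion. Thus we can take~$\cY^+ = \cY$, with the morphism to~$\cV$ composed with~$\iota$.

In the second case let~$U \subset \{xy = G\}$ be given by~$|x|,|y| < \epsilon$, with~$(z,w,t)$ in a small ball. It is Stein, Cohen--Macaulay and smooth in codimension~$2$, so~$\rH^1(U_{\mathrm{reg}},\cO) = 0$. Therefore, its class group embeds into~$\rH^2(U_{\mathrm{reg}},\ZZ)$. The open subset~$\{x \ne 0\}$ is homotopy equivalent to a circle. Hence the class group is generated by the divisors~$\{x = G_i = 0\}$, where~$G_i$ are the irreducible factors of~$G$.

We average over~$\mu_r$ and collect the factors with equal coefficients. This gives a factorization~$G = H_1 \cdots H_l$ such that the pullback of~$A$ is $\QQ$-linearly equivalent to
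\[
\textstyle\sum_j n_j \{x = H_j = 0\}, \qquad n_1 < \dots < n_l.
\]
The~$H_j$ can be chosen semi-invariant, and then they are invariant because~$H_j(0,w,0) \ne 0$.

Let~$\cZ(H_1,\dots,H_l)$ be the small modification of~$U$ glued from the charts
\[
\{x_jy_j = H_j(z,w,t)\}, \qquad x_1 = x, \quad x_{j+1} = y_j^{-1}, \quad y_l = y.
\]
The above divisor has degree~$n_{j+1} - n_j > 0$ on the $j$-th curve over the origin. Hence~$\cY = \cZ(H_1,\dots,H_l)/\mu_r$. We set~$\cY^+ = \cZ(H_l,\dots,H_1)/\mu_r$. Its central fiber is a normal small modification of~$V$ on which~$-A$ is relatively ample, so it is~$Y^+$. The singular points of both central fibers are among the origins of the charts, and the two spaces have the same charts with the same action of~$\mu_r$.
\end{proof}

\begin{corollary}\label{cor:transport}
Let~$X \to Y$ be a P-minimal resolution and~$\cX/D$ a deformation of~$X$. Then some P-minimal resolution~$X^+ \to Y^+$ has a deformation~$\cX^+/D$ with~$X^+_t$ bimeromorphic to~$X_t$ for all~$t$.
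\end{corollary}

\begin{proof}
The family~$\cX$ descends to~$\cY$. By Theorem~\ref{thm:chen}(1), the morphism~$\cX \to \cY$ is an isomorphism outside a subset which is finite over~$D$ and meets~$Y$ only at singular points. We use the isomorphisms of Lemma~\ref{lem:flop} to make the same modification of~$\cY^+$ near the points~$y^+$. This gives a smooth proper family~$\cX^+$ with fibers bimeromorphic to~$X_t$.

Since~$Y$ is $\QQ$-factorial, $X \to Y$ has a relatively ample exceptional divisor. So does~$X^+ \to Y^+$, hence~$X^+$ is projective. It has~$\delta(Y)$ exceptional divisors, so~$\delta(Y^+) \le \delta(Y)$. The same argument for the inverse flop and a trivial deformation gives the opposite inequality. Thus~$X^+$ is P-minimal.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mmp}}

We say that a smooth projective threefold~$X'$ {\sf follows~$\cX$} if it has a deformation~$\cX'/D$ with~$X'_t$ bimeromorphic to~$X_t$ for all small~$t$. This property is preserved by smooth blow-downs, because deformations descend.

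\begin{proposition}\label{prop:follows}
If some resolution of a normal projective threefold~$W$ follows~$\cX$, then every P-minimal resolution of~$W$ follows~$\cX$.
\end{proposition}

\begin{proof}
First, let~$Y$ be terminal and $\QQ$-factorial. We prove by induction on~$\delta(Y)$ that if one P-minimal resolution of~$Y$ follows~$\cX$, then all do. This is clear if~$\delta(Y) = 0$.

By Theorem~\ref{thm:chen}(2), it is enough to consider two P-minimal resolutions related by a P-flop~$X_1 \to Y_1 \dashrightarrow Y_2 \leftarrow X_2$ over~$Y$. The morphism~$Y_2 \to Y$ contracts a curve, so
\[
\delta(Y_2) = \rho(X_2/Y_2) < \rho(X_2/Y) = \delta(Y).
\]
If~$X_1$ follows~$\cX$, then some P-minimal resolution of~$Y_2$ does by Corollary~\ref{cor:transport}. Hence so does~$X_2$, by induction.

Together with Corollary~\ref{cor:transport}, this shows that following~$\cX$ is preserved by all P-flops. Now we apply Theorem~\ref{thm:chen}(2) to~$W$.
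\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mmp}]
Let~$X_0 = Y^0 \dashrightarrow \dots \dashrightarrow Y^k = Y$ be the given steps. We show by induction that the P-minimal resolutions of~$Y^i$ follow~$\cX$. Let~$Y^i \to W$ be the next divisorial or flipping contraction. A resolution of~$Y^i$ is a resolution of~$W$, so all P-minimal resolutions of~$W$ follow~$\cX$ by Proposition~\ref{prop:follows}. Since~$K_{Y^{i+1}}$ is nef over~$W$, Theorem~\ref{thm:chen}(1) shows that these include the P-minimal resolutions of~$Y^{i+1}$. It also shows that the latter are isomorphisms over the smooth locus.
\end{proof}

Note that if~$\rH^2(X_0,\cO) = 0$, an ample line bundle on~$X'_0$ extends to~$\cX'$. So in this case the family~$\cX'$ is projective.

\section{Quantum cohomology of del Pezzo fibrations}\label{sec:quantum}

\subsection{Blocks}

Let~$X$ be a smooth projective variety. We denote by~$\star$ the big quantum product on~$\rH^\bullet(X)$ with formal parameter~$\tau = \sum \tau_{2i} \in \rH^\ev(X)$. Consider the operator
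\[
\kappa = \Big(\mathrm{c}_1(X) + \sum (1-i)\tau_{2i}\Big) \star (-).
\]
Its entries are power series in~$\tau$ and the Novikov variables. We call its generalized eigenspaces over the algebraic closure of the fraction field the {\sf blocks} of~$X$. They are $\ZZ/2$-graded ideals. For any space~$L$ on which~$\kappa$ acts, we write~$L_u$ for the generalized eigenspace with eigenvalue~$u$.

All projective threefolds below have~$\rH^2(X,\cO_X) = 0$, so their even cohomology is spanned by Hodge classes. The blowup formula of~\cite{Ir}, in the form of~\cite[\S\S4--5]{KKPY}, then gives the following

\begin{theorem}\label{thm:blowup}
Let~$\tilde X$ be the blowup of such a threefold~$X$ in a smooth center~$B$ of codimension~$c$. The blocks of~$\tilde X$ are in bijection with the blocks of~$X$ together with~$c-1$ copies of the blocks of~$B$. This bijection preserves even and odd dimensions.
\end{theorem}

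\begin{definition}
We denote by~$\m(X)$ the sum of the dimensions of all blocks of~$X$ whose even part has dimension at least~$3$.
\end{definition}

Points and curves have no such blocks, so~$\m(X)$ is a birational invariant by weak factorization. It is also constant in smooth projective families, because Gromov--Witten invariants are.

\subsection{Blocks of a fibration}\label{ss:local}

Let~$f \colon X \to C$ be a morphism from a smooth projective threefold onto a curve of genus~$g \ge 1$, whose general fiber~$F$ is a rational surface. For~$p \in C$ we identify~$\rH^\bullet(X_p)$ with the cohomology of the preimage of a small disc, and we set
\[
L_p(X) = \Ker\big(\spc \colon \rH^\ev(X_p) \to \rH^\bullet(F)\big),
\]
where~$\spc$ is restriction to a nearby fiber.

Every stable map of genus~$0$ lands in a fiber of~$f$, so the evaluation maps remain proper over any open subset of~$C$. Compatibility of virtual classes with base change has the following consequences.
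\begin{itemize}
\item The usual formula defines a quantum product on~$\rH^\bullet(X_p)$. The restriction maps~$\rH^\bullet(X) \to \rH^\bullet(X_p) \to \rH^\bullet(F)$ respect~$\star$ and~$\kappa$, for the induced parameters.
\item The product on~$\rH^\bullet(X_p)$ depends only on the germ of~$f$ over an \'etale neighborhood of~$p$ and on the parameters. It is preserved by parallel transport in smooth, topologically locally trivial families of such germs.
\item The coefficients of~$\kappa$ are given by Borel--Moore classes on~$X \times_C X$, hence by morphisms~$Rf_*\CC \to Rf_*\CC[2i]$, see~\cite[\S8.6]{CG}. So~$\kappa$ acts on cohomology with supports and is compatible with Leray spectral sequences.
\end{itemize}

We need to keep track of the parameters. Let~$J \subset \rH^\bullet(F)$ be a graded subspace fixed by the monodromy at~$p$, such that~$\spc^{-1}(J)$ contains~$\mathrm{c}_1$ and a relatively ample class. By {\sf parameters of type~$J$} we mean that~$\tau$ is the formal point of~$\spc^{-1}(J)$, and that Novikov variables are identified when their curve classes have the same pairing with~$\spc^{-1}(J)$. If~$J' \subset J$ is another such subspace, parameters of type~$J'$ are a specialization of those of type~$J$.

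\begin{lemma}\label{lem:count}
Let~$J \subset \rH^\bullet(F)$ be the invariants of the global monodromy. The parameters of~$X$ induce parameters of type~$J$ at every~$p$, and for any~$u$ we have
\begin{equation}\label{eq:even}
\dim \rH^\ev(X)_u = 2\dim J_u + \sum_{p \in C} \dim L_p(X)_u.
\end{equation}
Moreover, if~$\kappa$ acts on~$V = J^\perp \subset \rH^2(F)$ by the scalar~$u$, then
\begin{equation}\label{eq:odd}
\dim \rH^\odd(X)_u \ge (2g-2)\dim V + \#\{p \mid \text{the monodromy at~$p$ is nontrivial}\}.
\end{equation}
\end{lemma}

\begin{proof}
Let~$C^\circ \subset C$ be an affine open subset over which~$f$ is smooth, and let~$X^\circ$ be its preimage. The monodromy group is finite and~$\rH^\odd(F) = 0$. Hence~$\rH^\ev(X^\circ) \cong J \cong \rH^\ev_c(X^\circ)$. The map~$\rH^\ev(X) \to \rH^\ev(X^\circ)$ is surjective by the global invariant cycle theorem. Its dual is therefore injective, and we have an exact sequence
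\[
0 \to \rH^\ev_c(X^\circ) \to \rH^\ev(X) \to \bigoplus_{p \notin C^\circ} \rH^\ev(X_p).
\]
By the Wang sequence, a class in~$L_p(X)$ vanishes over the punctured disc. So it comes from cohomology with support in~$X_p$, and it extends to a global class vanishing on the other fibers. Thus the image of the last arrow is an extension of~$J$ by~$\bigoplus L_p(X)$. This proves the first claim and~\eqref{eq:even}.

Let~$\mathbb{V}$ be the local system with fiber~$V$. The image of~$\rH^1_c(C^\circ,\mathbb{V}) \to \rH^1(C^\circ,\mathbb{V})$ is a subquotient of~$\rH^\odd(X)$ on which~$\kappa$ acts by~$u$. Since~$V$ has no invariants, its dimension is~$(2g-2)\dim V + \sum_p \operatorname{codim} V^{T_p}$, where~$T_p$ is the monodromy at~$p$. This gives~\eqref{eq:odd}.
\end{proof}

\subsection{Del Pezzo surfaces}

Let~$F$ be a del Pezzo surface of degree~$d \le 3$, and set~$n = 8 - d \in \{5,6,7\}$. A {\sf conic class}~$\phi$ is the fiber class of a conic bundle~$F \to \P^1$. Given~$\phi$, we can represent~$F$ as the blowup of~$\P^1 \times \P^1$ in points~$(x_i,y_i)$, $1 \le i \le n$, so that the conic bundle is the first projection. The~$x_i$ are its critical values, and the~$y_i$ are the critical values of the second projection.

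Normalizing the first three points to~$(0,0)$, $(1,1)$, $(\infty,\infty)$, we identify the fine moduli space~$M$ of marked del Pezzo surfaces with an open subset of~$\mathbb{A}^{2(n-3)}$. The Weyl group~$\mathrm{W} = \mathrm{W}(\mathrm{E}_{9-d})$ acts on~$M$ and on its universal family. The stabilizer of~$\phi$ is~$\mathrm{W}_\phi = \mathrm{W}(\mathrm{D}_n)$. We have orthogonal decompositions
\[
\rH^\bullet(F) = J \oplus V = J_\phi \oplus V_\phi,
\qquad
J = \langle 1, K_F, \mathrm{pt} \rangle, \quad J_\phi = \langle 1, K_F, \phi, \mathrm{pt} \rangle,
\]
into the invariants and the reflection representation of~$\mathrm{W}$ and~$\mathrm{W}_\phi$, respectively.

\begin{lemma}\label{lem:fiber}
For parameters of type~$J$, the operator~$\kappa$ acts on~$V$ by a scalar~$u$. There is~$\sigma \in J$ such that~$v \star v' = (v,v')\sigma$ for all~$v,v' \in V$, and we have~$\dim J_u \ge 2$. The same holds for~$J_\phi$ and~$V_\phi$.
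\end{lemma}

\begin{proof}
The group acts by monodromy and fixes the parameters, so it preserves~$\star$ and~$\kappa$. The first claim follows from Schur's lemma. The reflection representations of~$\mathrm{E}_6$, $\mathrm{E}_7$, $\mathrm{E}_8$, $\mathrm{D}_5$, $\mathrm{D}_6$, $\mathrm{D}_7$ have no cubic invariants. Hence~$V \star V \subset J$, which gives the second claim. Note that~$(\sigma,1) = 1$, so~$\sigma \ne 0$.

The equality~$(v \star v) \star v' = v \star (v \star v')$ for~$v \perp v'$ shows that~$\sigma \star V = 0$. The block containing~$V$ is an ideal, so it contains~$\sigma$. Its unit is invariant and acts on~$V$ as the identity. This unit and~$\sigma$ are therefore linearly independent elements of~$J_u$.
\end{proof}

For a point~$p$ of a curve~$C$, let~$K_p$ be the fraction field of the henselization of~$\cO_{C,p}$, and let~$s$ be a local parameter.

\begin{definition}\label{def:bad}
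Let~$\Sigma$ be a del Pezzo surface of degree at most~$3$ over~$\CC(C)$. A point~$p \in C$ is {\sf good} if
\begin{enumerate}
\item the monodromy at~$p$ acts trivially on the geometric Picard group, and
\item for every conic class, the critical values~$x_1,\dots,x_n \in \P^1(K_p)$ have distinct reductions in a suitable coordinate.
\end{enumerate}
Otherwise, $p$ is {\sf bad}.
\end{definition}

\subsection{Bad points with trivial monodromy}

Assume that~(1) holds at~$p$, but~(2) fails for a conic class~$\phi$. Then~$\Sigma_{K_p}$ is given by a point~$\gamma = (x_i,y_i) \in M(K_p)$.

Over a neighborhood of~$p$, let~$S$ be the minimal resolution of the stable model of the pointed curve~$(\P^1;x_1,\dots,x_n)$. The~$x_i$ are disjoint sections of~$S$. The central fiber is a reduced tree with more than one component, so it has two distinct end components~$R$ and~$R'$. By stability, we may assume that~$x_1,x_2$ meet~$R$ and~$x_3,x_4$ meet~$R'$. Let
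\[
Z \to S \times \P^1
\]
be the blowup of the disjoint sections~$(x_i,y_i)$, with exceptional divisors~$E_i$. This is a regular model of~$\Sigma_{K_p}$. Since~$-K_Z$ is ample over~$S$, there is a relatively ample class on~$Z$ whose specialization lies in~$J_\phi$.

\begin{lemma}\label{lem:model}
For parameters of type~$J_\phi$ we have~$L_p(Z)_u \ne 0$, where~$u$ is the eigenvalue of~$\kappa$ on~$V_\phi$.
\end{lemma}

\begin{proof}
Over a small disc we have~$\rH^\bullet(Z) = \rH^\bullet(S \times \P^1) \oplus \bigoplus \CC E_i$. Set~$\beta = E_1 - E_2$ and~$\beta' = E_3 - E_4$.

Choose an affine coordinate on~$S$ along the complement of the node in~$R$, and an affine coordinate on~$\P^1$ in which the~$y_i$ are finite. Replace the first two sections~$z_i = (x_i,y_i)$ by
\[
(1-\lambda)z_1 + \lambda z_2 \qquad\text{and}\qquad \lambda z_1 + (1-\lambda)z_2.
\]
For all but finitely many~$\lambda \in \CC$ the $n$ sections remain disjoint near the central fiber. Parallel transport from~$\lambda = 0$ to~$\lambda = 1$ gives an involution~$T$ of~$\rH^\bullet(Z_p)$. It swaps~$E_1$ and~$E_2$ and fixes the other summands, so its anti-invariant part is~$\CC\beta$.

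If~$\spc(a) \in J_\phi$, then~$Ta - a$ is a multiple of~$\beta$ with zero specialization, so it vanishes. Thus~$T$ fixes the parameters and commutes with~$\kappa$. It follows that~$\beta$ is an eigenvector of~$\kappa$. Its eigenvalue is~$u$, because~$\spc(\beta) \in V_\phi$. The same is true for~$\beta'$. By associativity, the element
\[
w = \beta \star \beta - \beta' \star \beta'
\]
satisfies~$\kappa w = uw$. By Lemma~\ref{lem:fiber} we have~$\spc(w) = -2\sigma + 2\sigma = 0$, so~$w \in L_p(Z)$. Finally, the constant term of~$w$ is~$\beta^2 - \beta'^2$. Its integral over the preimage of~$R$ equals~$-2$, hence~$w \ne 0$.
\end{proof}

The model~$Z$ need not carry an ample class of type~$J$, so it need not occur in a projective model of~$\Sigma$. Therefore, we have to pass to its blowups.

\begin{proposition}\label{prop:local}
Let~$X \to Z$ be a sequence of blowups with smooth centers in the central fiber. For parameters of type~$J_\phi$ we have~$L_p(X)_u \ne 0$.
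\end{proposition}

\begin{proof}
We will place the germs in projective threefolds with monodromy group~$\mathrm{W}_\phi$ and apply Theorem~\ref{thm:blowup}.

First, we may replace~$\gamma$ by any~$\gamma' \equiv \gamma \bmod s^k$, if~$k \gg 0$. Indeed, the points~$\gamma + \lambda(\gamma' - \gamma)$ define a smooth family~$Z_\lambda$ of blowups of~$S \times \P^1$. Locally along the central fiber, $Z_\lambda$ is isomorphic to~$Z$ by a translation, and these isomorphisms agree on overlaps modulo a high power of~$s$. An automorphism congruent to the identity modulo~$s^j$, $j \ge 2$, preserves any center in the central fiber. It lifts to an automorphism of the blowup congruent to the identity modulo~$s^{j-1}$. So the blowups can be performed for all~$\lambda$. They give a smooth family~$X_\lambda$ with constant central fiber, and by~\S\ref{ss:local} our claim does not depend on~$\lambda$.

Next, we construct a suitable~$\gamma'$. Let~$\overline M$ be a smooth projective $\mathrm{W}_\phi$-equivariant compactification of~$M$, and set~$P = \overline M \times \P(V_\phi \oplus \CC)$. Choose a line~$a_0 + sa_1$ in~$V_\phi$ such that~$a_0$ has trivial stabilizer. Then~$(\gamma(s), a_0 + sa_1)$ maps to a smooth arc in the smooth locus of~$P/\mathrm{W}_\phi$.

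Take a general complete intersection curve of high degree tangent to this arc to high order, and let~$C'$ be its normalization. By Bertini's theorem the curve is smooth at the point of tangency~$p'$, and its preimage in~$P$ is irreducible. The universal family descends to a del Pezzo surface~$\Sigma'$ over~$\CC(C')$ with monodromy group~$\mathrm{W}_\phi$. In a suitable local parameter at~$p'$, it is given by a point~$\gamma' \equiv \gamma \bmod s^k$. From now on we assume~$\gamma = \gamma'$.

There is a relatively very ample line bundle on~$Z$ whose restriction to the generic fiber is a combination of~$K$ and~$\phi$ defined on~$\Sigma'$. Its sections form a lattice, and any lattice over the henselization is defined over~$\cO_{C',p'}$. Hence~$\Sigma'$ has a smooth projective model~$\mathbf{Z} \to C'$ with germ~$Z$ at~$p'$.

We now replace~$C'$ by a double covering branched at many general points, and~$p'$ by one of its preimages. This preserves the monodromy group, only doubles the number of singular fibers, and makes~$g = g(C')$ as large as we wish. Let~$\mathbf{X} \to \mathbf{Z}$ be the given sequence of blowups, performed over~$p'$.

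The spaces~$\rH^\bullet(\mathbf{Z})$ and~$\rH^\bullet(\mathbf{X})$ have dimension~$2g(n+4) + O(1)$. By~\eqref{eq:odd}, their $u$-blocks have dimension at least~$(2g-2)n$. Since~$n \ge 5$, for large~$g$ this exceeds half of either total dimension. So the two $u$-blocks correspond to each other in Theorem~\ref{thm:blowup}, and they have the same even dimension. In~\eqref{eq:even} all the terms for~$\mathbf{Z}$ and~$\mathbf{X}$ agree, except possibly those at~$p'$. Hence these agree as well, and Lemma~\ref{lem:model} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bad}}

Since~$\m(X)$ is a birational invariant, we are free to choose the model. Start with any smooth projective model of~$\Sigma$. At each bad point~$p$ with trivial monodromy, choose~$\phi$ and~$Z$ as above. Resolve the map from~$Z$ to our model by blowups with smooth centers in the central fiber. The resulting morphism to the model is the blowup of an ideal containing a power of~$s$, and such an ideal is defined globally. Thus we obtain a smooth projective model~$X$ whose germ at each of these points is as in Proposition~\ref{prop:local}.

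Since~$\rho(\Sigma) = 1$, the monodromy invariants are equal to~$J$. Let~$u$ be the eigenvalue of~$\kappa$ on~$V$. By Proposition~\ref{prop:local}, at each of the above points the identity
\[
\det\big((\kappa - u)\vert_{L_p(X)}\big) = 0
\]
holds for parameters of type~$J_\phi$, with~$u$ understood as the eigenvalue on~$V_\phi$. It specializes to the same identity for parameters of type~$J$, because~$J \subset J_\phi$ and~$V_\phi \subset V$.

By~\eqref{eq:even} and Lemma~\ref{lem:fiber}, the even dimension of the $u$-block is at least~$4$ plus the number of bad points with trivial monodromy. In particular, this block contributes to~$\m(X)$. By~\eqref{eq:odd}, its odd dimension is at least the number of the other bad points. \qed

\section{Deformations of Mori fiber spaces}\label{sec:proof}

In this section all threefolds are rationally connected. Recall that this property is a birational and deformation invariant~\cite{KMM}.

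\subsection{Del Pezzo pencils}

\begin{definition}
A {\sf del Pezzo pencil} on~$X$ is a rational map~$\pi \colon X \dashrightarrow \P^1$ whose generic fiber is birational to a del Pezzo surface~$\Sigma$ of degree at most~$3$ and Picard number~$1$ over~$\CC(\P^1)$.
\end{definition}

By the theorems of Segre, Manin and Iskovskikh~\cite{Is}, every two-dimensional Mori fiber space over~$\CC(\P^1)$ birational to~$\Sigma$ is isomorphic to~$\Sigma$.

Choose a smooth projective model~$X$ on which~$\pi$ is a morphism, and a double covering~$C \to \P^1$ branched at four regular values. We set
\[
\mu(\pi) = \m(X \times_{\P^1} C).
\]
This does not depend on~$C$ by deformation invariance of~$\m$. Hence it does not depend on the model either, by birational invariance.

\begin{proposition}\label{prop:bounded}
The birational degree of~$X$ is bounded in terms of~$\mu(\pi)$.
\end{proposition}

\begin{proof}
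For general~$C$ the surface~$\Sigma_{\CC(C)}$ still has Picard number~$1$, and the preimages of bad points are bad. So~$\Sigma$ has at most~$\mu(\pi)$ bad points by Theorem~\ref{thm:bad}.

Let~$B \to \P^1$ be the Galois covering that splits the Picard group, with group~$G \subset \mathrm{W}$. It is branched only at bad points, so its genus is bounded. A marking of~$\Sigma_{\CC(B)}$ gives normalized coordinates~$x_i,y_i \in \CC(B)$, $4 \le i \le n$. These are cross-ratios of critical values of conic bundles, so they take the values~$0,1,\infty$ only over bad points. By the Riemann--Hurwitz formula, each of them is constant or has degree at most~$2g(B) - 2 + |G|\mu(\pi)$.

We have~$\CC(X) = \CC(B)(x,y)^G$, where~$x,y$ are the coordinates on~$\P^1 \times \P^1$. An element~$h \in G$ takes~$x,y$ to the coordinates associated with another marking. These are rational functions of~$x,y,x_i,y_i$ from a finite list, which depends only on the action of~$\mathrm{W}$ on the universal family over~$M$.

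Let~$t$ be a coordinate on~$\P^1$, and choose~$\theta$ of bounded degree such that~$\CC(B) = \CC(t,\theta)$. Then~$\CC(X)$ is generated by~$t$ and the coefficients of the polynomial
\[
\prod_{h \in G}\big(T_0 - T_1h(\theta) - T_2h(x) - T_3h(y)\big).
\]
All these functions have polar divisors of bounded multidegree on~$B \times \P^1 \times \P^1$. Hence they map it onto a birational model of~$X$ of bounded degree.
\end{proof}

\begin{proposition}\label{prop:sarkisov}
There is a constant~$N$ such that, if~$X$ has a del Pezzo pencil~$\pi$ with~$\mu(\pi) > N$, then
\begin{enumerate}
\item for any birational map from~$X$ to a Mori fiber space~$Y \to S$, we have~$S \cong \P^1$ and the induced pencil is~$\pi$;
\item $X$ is not birational to a terminal Fano threefold.
\end{enumerate}
\end{proposition}

\begin{proof}
Let~$Y \to \P^1$ be a Mori fiber space inducing~$\pi$. Assume there is a birational map~$Z \dashrightarrow Y$ extracting no divisors, where~$Z$ is terminal and~$-K_Z$ is nef and big. We claim that~$\mu(\pi)$ is then bounded by a universal constant~$N$.

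By~\cite{KMMT} there are universal~$k$ and~$e$ such that~$|-kK_Z|$ is base point free and defines a birational morphism onto a threefold of degree at most~$e$. On a common resolution of~$Z$ and~$Y$, let~$H$ be the pullback of~$-kK_Z$ and~$F$ the fiber class. The transform of~$|-kK_Z|$ is contained in~$|-kK_Y|$. Restricting it to a general fiber gives~$H^2 \cdot F \le 3k^2$, so
\[
(H+F)^3 \le e + 9k^2.
\]
Thus the graph of the pencil belongs to a bounded family, and so does its base change to~$C$. Members of a bounded family have resolutions with bounded Betti numbers. Since~$\m$ is at most the sum of the Betti numbers, the claim follows.

Now let~$\mu(\pi) > N$. The relative minimal model program gives a Mori fiber space over~$\P^1$ inducing~$\pi$. We decompose the map from it to any other Mori fiber space into Sarkisov links~\cite{Co}. A link starting at~$Y \to \P^1$ is defined either over~$\P^1$ or over a point. In the second case~$Y$ is isomorphic in codimension~$1$ to a terminal weak Fano threefold~\cite[\S3.A]{BLZ}, which contradicts the claim. In the first case the generic fiber over~$\P^1$ of the other side is a two-dimensional Mori fiber space birational to~$\Sigma$. So the other side is again a Mori fiber space over~$\P^1$ inducing~$\pi$. This proves~(1) by induction.

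If~$X$ were birational to a terminal Fano threefold, we could run the minimal model program on a small $\QQ$-factorialization~$Z$ of it. By~(1), the output would contradict the claim. This proves~(2).
\end{proof}

We say that~$X$ is {\sf large} if it has a del Pezzo pencil with~$\mu(\pi) > N$. This is a birational property.

\begin{proposition}\label{prop:large}
In a smooth projective family with connected base, either all fibers are large or none is. In the first case the degree of~$\Sigma$ is constant.
\end{proposition}

\begin{proof}
It is enough to prove that both claims hold near the center of any disc. Let~$Y_0 \to S_0$ be a Mori fiber space obtained from~$X_0$ by the minimal model program. By Theorem~\ref{thm:mmp}, we may assume that~$X_0$ is a resolution of~$Y_0$ which is an isomorphism outside finitely many points of~$Y_0$. The family descends to~$\cX \to \cY \to \cS$.

If~$S_0$ is a point, all~$Y_t$ are terminal Fano threefolds. If~$S_0$ is a surface, the general fiber of~$X_t \to S_t$ is~$\P^1$, so all~$X_t$ are birational to Mori conic bundles. In both cases no fiber is large, by Proposition~\ref{prop:sarkisov}.

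If~$S_0$ is a curve, then~$\cS = \P^1 \times D$. The general fiber~$F$ of~$\pi_t \colon X_t \to \P^1$ is a del Pezzo surface of constant degree~$d$. The Picard number of the generic fiber is the rank of the restriction~$\rH^2(X_t) \to \rH^2(F)$. This rank does not depend on~$t$, so it equals~$1$. By Proposition~\ref{prop:sarkisov}(1), the threefold~$X_t$ is large if and only if~$d \le 3$ and~$\mu(\pi_t) > N$.

Finally, choose~$C \to \P^1$ branched at four regular values of~$\pi_0$. Then the threefolds~$X_t \times_{\P^1} C$ form a smooth projective family, so~$\mu(\pi_t)$ is constant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We need the following known result. Recall that every conic bundle is birational to a standard one, see~\cite{P18}.

\begin{theorem}\label{thm:conic}
Let~$X \to S$ be a standard conic bundle over a rational surface, with discriminant~$\Delta$.
\begin{enumerate}
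\item If~$|2K_S + \Delta| \ne \varnothing$, then a smooth projective model of~$X$ has a block of even dimension at least~$3$ \textup{(\cite[Theorem~B and~\S4]{CKPZ})}.
\item If~$|2K_S + \Delta| = \varnothing$, then~$X$ is rational or birational to a cubic threefold \textup{(\cite[\S\S8--10]{P18})}.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have~$\m(\P^3) = 0$, and~$\P^3$ is not large by Proposition~\ref{prop:sarkisov}(2). Let~$X$ be deformation-birationally equivalent to~$\P^3$. Then~$X$ is rationally connected and~$\m(X) = 0$. Moreover, $X$ is not large, by Proposition~\ref{prop:large}. Let~$Y \to S$ be a Mori fiber space birational to~$X$.

If~$S$ is a point, then~$Y$ belongs to a bounded family by~\cite{KMMT}.

If~$S$ is a surface, the equality~$\m(X) = 0$ excludes the first case of Theorem~\ref{thm:conic}. Hence~$\bd(X) \le 3$.

Finally, let~$S = \P^1$ and let~$d$ be the degree of the generic fiber. This fiber has a rational point, so~$X$ is rational if~$d \ge 5$, see~\cite{Is}. If~$d = 4$, the blowup of a general rational point is a cubic surface with a line. Then~$X$ is birational to a conic bundle, and we are in the previous case. If~$d \le 3$, the fibration is a del Pezzo pencil with~$\mu(\pi) \le N$, and Proposition~\ref{prop:bounded} bounds~$\bd(X)$.
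\end{proof}

\subsection{Corollaries}

Corollary~\ref{cor:invariance} is a special case of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
Let~$d_1$ be the bound of Proposition~\ref{prop:bounded} for~$\mu(\pi) \le N$. Then~$X$ is large. By Proposition~\ref{prop:large}, the threefold~$X'$ is also large, with a pencil of the same degree. It remains to apply Proposition~\ref{prop:sarkisov}(1).
\end{proof}

\end{document}
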